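\documentclass{amsproc}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{Theorem}{Theorem}
\numberwithin{equation}{section}

\begin{document}
\title[Conformal boundaries of mean convex manifolds]{Conformal boundaries of mean convex three-manifolds with positive scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study which closed Riemann surfaces bound a compact three-manifold with positive scalar curvature and mean convex boundary. Using stable free boundary discs, we prove that such a surface is uniformized by a Schottky group with critical exponent less than $1$. An exponent less than $1/2$ is known to be sufficient. We show that the constant $1$ is optimal for the group determined by the fill-in, and that $1/2$ is optimal as well: there are Riemann surfaces with exponent arbitrarily close to $1/2$ on which no conformal metric bounds a compact three-manifold, of any topology, with nonnegative scalar curvature and nonnegative boundary mean curvature.
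\end{abstract}

\section{Introduction and main results}

Nonnegative scalar curvature imposes strong restrictions on the boundary of a compact manifold once the mean curvature has a sign. The model result is the bound of Shi and Tam \cite{ST} on the total mean curvature. Further upper bounds were obtained by Wang \cite{W} for tori, and by B\"ar \cite{Ba} and Frenck, Hanke and Hirsch \cite{FHH} for general boundaries. Less is known about existence. Shi, Wang and Wei \cite{SWW} proved that every boundary metric extends with positive scalar curvature, and Miao \cite[Question 2]{Mi} asked whether some fill-in can always be chosen with positive mean curvature. For surfaces there is no topological obstruction, since every handlebody carries such a metric; the possible three-manifolds were classified by Carlotto and Li \cite{CL}.

The problem becomes much more flexible if only the conformal class of the boundary is prescribed. It then asks for the sign of the relative Yamabe invariant of Akutagawa and Botvinnik \cite{AB}. The obstructions in the literature are spinorial. Gursky and Han \cite{GH} found one for conformal classes on $\mathbb S^7$ filled by the ball. Cecchini, Hirsch and Zeidler \cite{CHZ} used harmonic spinors to exclude spin fill-ins of certain manifolds of dimension at least three. Both results restrict the topology of the fill-in, and neither applies to surfaces.

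In this paper we treat the conformal problem for surfaces, allowing all fill-ins. Let $(M,g)$ be a compact three-manifold with scalar curvature $R$, and let $H$ be the mean curvature of $\partial M$, positive for the unit ball. The Yamabe constant is
$$
Q_g^{1,0}(M,\partial M)=\inf_{\varphi>0}\frac{\int_M(8\|\nabla\varphi\|^2+R\varphi^2)dV+2\int_{\partial M}H\varphi^2d\sigma}{\big(\int_M\varphi^6dV\big)^{1/3}}.
$$
It is nonnegative when $R\geq0$ and $H\geq0$. The question is whether every closed Riemann surface is a boundary component of some $(M,g)$ with $Q_g^{1,0}(M,\partial M)\geq0$.

Our results are stated in terms of Schottky groups. Every closed Riemann surface of genus $m\geq2$ can be written, in infinitely many ways, as $\Omega/\Gamma$, where $\Gamma$ is a Schottky group of rank $m$ and $\Omega=\Omega(\Gamma)$ is its domain of discontinuity. The critical exponent $\delta(\Gamma)$ of the Poincar\'e series $\sum_{\gamma\in\Gamma}|\gamma'|^t$ equals the Hausdorff dimension of the limit set $\Lambda(\Gamma)$.

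A sufficient condition comes from the theory of conformally flat manifolds of Schoen and Yau \cite{SY} and Nayatani \cite{Na}. Suppose that $\delta(\Gamma)<1/2$ and let $\Gamma$ act on the unit ball. Each function $u=|\gamma'|^{1/2}$ satisfies $\Delta u=0$ in the ball and $2\partial_\nu u+u>0$ on the sphere. Hence $(\sum_\gamma|\gamma'|^{1/2})^4|dx|^2$ descends to a metric with $R=0$ and $H>0$ on a handlebody bounded by $\Omega/\Gamma$. Our first theorem is a necessary condition, valid for arbitrary metrics.

\begin{Theorem}\label{nec}
Let $(M,g)$ be a compact three-manifold with $Q_g^{1,0}(M,\partial M)>0$, and let $\Sigma$ be an orientable component of $\partial M$ of genus $m\geq2$. Then $\Sigma$ is conformal to $\Omega/\Gamma$ for a Schottky group $\Gamma$ with
$$\delta(\Gamma)<1.$$
If $M$ is a handlebody, $\Omega$ is the boundary of its universal cover. Moreover:
\begin{itemize}
\item[I)] Suppose that $R>0$ and $H>0$. If $\gamma\in\Gamma\setminus\{1\}$ is normalized as $\gamma(z)=\lambda z$ with $|\lambda|>1$, then, in the lifted metric,
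\begin{equation}\label{main}
\int_{\Omega/\langle\gamma\rangle}H\,\big\|\nabla\log|z|\big\|\,d\sigma\leq2\pi\log|\lambda|.
\end{equation}
\item[II)] There are handlebodies in $\mathbb R^3$ with $H>0$ for which $\delta(\Gamma)$ is arbitrarily close to $1$.
\end{itemize}
\end{Theorem}

It is natural to ask whether the sufficient condition can be pushed from $1/2$ towards $1$. The next theorem shows that it cannot be improved at all, and answers the question above in the negative.

\begin{Theorem}\label{nonex}
For every $\varepsilon>0$ there are a classical Schottky group $\Gamma_\varepsilon$ with $\delta(\Gamma_\varepsilon)<\frac12+\varepsilon$ and a neighborhood $\mathcal U$ of $\Omega(\Gamma_\varepsilon)/\Gamma_\varepsilon$ in moduli space with the following property. If $(M,g)$ is any compact three-manifold and some component of $\partial M$ is conformal to a surface in $\mathcal U$, then
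$$Q_g^{1,0}(M,\partial M)<0.$$
In particular, $(M,g)$ cannot satisfy both $R\geq0$ and $H\geq0$.
\end{Theorem}

The starting point is the argument of Barros and Cruz \cite{BC}, which extends the work of Ambrozio \cite{A}. They combine the Gauss equation with the boundary identity $\Pi(N,N)=H-\kappa$ to turn the second variation of a free boundary hypersurface into a conformally invariant inequality, and then repeat the computation along a foliation. We also use these identities twice. Applied to volume-minimizing surfaces, they give a system of free boundary discs, along which covers of $M$ can be cut without losing mean convexity. Applied to the leaves of a harmonic map to the circle, they give an inequality which sees the conformal structure of the boundary. This second step uses the level set method of Stern \cite{St} and Bray and Stern \cite{BS}, with Dirichlet data. A boundary angle like ours occurs in the quasi-local mass of Alaee, Khuri and Yau \cite{AKY}.

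\begin{remark}
Miao's question has a negative answer for every metric in every conformal class of $\mathcal U$. Also, no surface of $\mathcal U$ embeds conformally as a two-sided minimal surface in a closed three-manifold with $R\geq0$, as one sees by cutting along it. We do not characterize the fillable surfaces with $1/2\leq\delta<1$, and our methods are limited to dimension three.
\end{remark}

The paper is organized as follows. Section \ref{prelim} collects facts on the Yamabe constant, free boundary surfaces and Kleinian groups. Section \ref{upper} contains the level set inequality. Theorems \ref{nec} and \ref{nonex} are proved in Sections \ref{four} and \ref{five}.

\section{Preliminaries and Notations}\label{prelim}

We write $\nu$ for the outward unit normal of $\partial M$ and $\Pi(X,Y)=\langle\nabla_X\nu,Y\rangle$, so that $H=\operatorname{tr}\Pi$. We call $(M,\Sigma)$ \emph{admissible} if $M$ is compact, connected and oriented, $R>0$ on $M$, $H>0$ on all of $\partial M$, and $\Sigma$ is a component of $\partial M$. We put $\partial_0M=\partial M\setminus\Sigma$. The pair is \emph{reduced} if moreover $H^1(M;\mathbb R)\to H^1(\Sigma;\mathbb R)$ is injective. By duality, this is equivalent to $H_2(M,\partial_0M;\mathbb R)=0$.

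\subsection{The sign of the Yamabe constant}

\begin{lemma}\label{sign}
If $Q_g^{1,0}(M,\partial M)>0$, then $g$ is conformal to a metric with $R>0$ and $H>0$. If $Q_g^{1,0}(M,\partial M)=0$ and $\partial M$ has a component of negative Euler characteristic, then $g$ is a smooth limit of metrics with positive Yamabe constant.
\end{lemma}

\begin{proof}
The Yamabe constant has the sign of the first eigenvalue $\lambda_1$ of $-8\Delta+R$ under the condition $4\partial_\nu u+Hu=0$; see \cite{E}. If $\lambda_1>0$, the solution of $-8\Delta u+Ru=1$, $4\partial_\nu u+Hu=1$ is positive, and we take $u^4g$. If $\lambda_1=0$, we may assume $R=0$ and $H=0$. The derivative of $\lambda_1$ in a direction $\dot g$ is then
$$-\frac1{vol(M)}\Big(\int_M\langle Ric,\dot g\rangle dV+\int_{\partial M}\langle\Pi,\dot g\rangle d\sigma\Big).$$
If it vanished for all $\dot g$, then $M$ would be flat with totally geodesic boundary, contradicting the Gauss-Bonnet Theorem.
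\end{proof}

An orientable boundary component lifts to the orientation cover. Thus it suffices to consider oriented manifolds in both theorems.

\subsection{Free boundary surfaces and stability}

\begin{lemma}\label{min}
Let $(M,\Sigma)$ be admissible and let $\partial'$ be a union of components of $\partial M$. Every class in $H_2(M,\partial';\mathbb Z)$ is an integer combination of pairwise disjoint, properly embedded minimal spheres and free boundary minimal discs with boundary in $\partial'$. Each disc $S$ satisfies $\int_{\partial S}H\leq2\pi$.
\end{lemma}

\begin{proof}
Minimize mass in the class. The strictly mean convex boundary is a barrier, and the minimizer is a disjoint union of smooth, two-sided, stable free boundary surfaces with multiplicities; see \cite{Gr,A}. Let $S$ be a component, with normal $N$, second fundamental form $h^S$, Gauss curvature $K$ and boundary geodesic curvature $\kappa$. As in \cite{A,BC}, we insert
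$$Ric(N,N)=\tfrac12\big(R-2K-\|h^S\|^2\big),\qquad\Pi(N,N)=H-\kappa$$
in the stability inequality for the constant function. This gives
$$\frac12\int_S\big(R+\|h^S\|^2\big)+\int_{\partial S}H\leq2\pi\chi(S),$$
and the lemma follows.
\end{proof}

\begin{lemma}\label{cap}
Cut $M$, or a cover of $M$, along finitely many disjoint surfaces as in Lemma \ref{min} or their lifts. Any compact piece can be modified, in an arbitrarily small neighborhood of the new faces, so that it has smooth boundary, $R>0$ and $H>0$.
\end{lemma}

\begin{proof}
Multiply the metric by $(1+\epsilon f)^4$, where $f$ is supported near the new faces and has positive outward derivative on them. For small $\epsilon>0$ we still have $R>0$, and all faces are strictly mean convex. They meet at right angles. Such a corner is rounded with $H>0$ in the standard way, by a level set of a regularized maximum of the two signed distance functions.
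\end{proof}

\subsection{Basic facts about Kleinian groups}
We use the following results.

\begin{itemize}
\item[(K1)] (Koebe; see \cite{AS,Ma}.) Suppose that $m$ disjoint simple closed curves cut a Riemann surface of genus $m$ into a connected planar surface. The cover defined by their normal closure is $\Omega(\Gamma)$, with a Schottky group $\Gamma$ as deck group. Every injective holomorphic map $\Omega(\Gamma)\to\widehat{\mathbb C}$ is M\"obius. Nontrivial finitely generated subgroups of $\Gamma$ are Schottky groups.
\item[(K2)] (Sullivan \cite{Su1,Su2}.) The Poincar\'e series of a Schottky group diverges at $\delta(\Gamma)$. If $\delta(\Gamma)\leq1$, the bottom $\lambda_0$ of the spectrum of $\mathbb H^3/\Gamma$ is $1$.
\item[(K3)] (J\o rgensen and Klein \cite{JK}, Bishop and Jones \cite{BJ}.) Let $G_i$ be nonelementary Kleinian groups with a fixed number of generators, which converge to generators of a group $G$. Then $G$ is discrete and $\dim\Lambda(G)\leq\liminf\dim\Lambda(G_i)$. The limit set of a finitely generated Kleinian group is totally disconnected, or is a circle, or has dimension greater than $1$.
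\item[(K4)] Let $\Gamma$ be a Schottky group of rank $m\geq2$ and let $C$ be the convex core of $\mathbb H^3/\Gamma$. Canary \cite{C} proved that $\lambda_0\,vol(C)\leq cm$. Bridgeman and Canary \cite{BrC} proved that the bending lamination has length $\ell\leq cm$ if the Poincar\'e metric of $\Omega$ has injectivity radius at least $1$. Here $c$ is universal.
\end{itemize}

The unit neighborhood $C_1$ of $C$ has volume $vol(C)+\int_0^1\big(4\pi(m-1)\cosh^2t+\ell\sinh t\cosh t\big)dt$. So if $\delta(\Gamma)\leq1$ and $\Omega$ has injectivity radius at least $1$, then
\begin{equation}\label{core}
vol(C_1)\leq V_0\,m
\end{equation}
for a universal constant $V_0$.

\section{An upper bound for the mean curvature}\label{upper}

\begin{proposition}\label{level}
Let $(W,\Sigma)$ be reduced, and let $u_0:\Sigma\to\mathbb R/\mathbb Z$ be a nonconstant harmonic map which extends continuously to $W$. Let $u$ be a harmonic extension with $\partial_\nu u=0$ on $\partial_0W$, and put $S_t=u^{-1}(t)$. Then, for almost every $t$, each component of $S_t$ meets $\Sigma$, and
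\begin{equation}\label{chi}
\int_\Sigma H\|\nabla u_0\|d\sigma\leq2\pi\int_0^1\chi(S_t)\,dt.
\end{equation}
\end{proposition}

\begin{proof}
Call $t$ regular if it is a regular value of $u$ and of $u|_{\partial W}$. The form $*du$ is closed, pulls back to zero on $\partial_0W$, and has positive integral over each component of a regular $S_t$. Since $H_2(W,\partial_0W;\mathbb R)=0$, each component meets $\Sigma$. In particular, $\chi(S_t)$ is bounded above.

Put $v=\|\nabla u\|$ and $v_\epsilon=\sqrt{v^2+\epsilon}$. Bochner's formula gives $\Delta v_\epsilon\geq-Cv$ everywhere. On regular level sets, the Gauss equation gives, as in \cite{St},
$$\Delta v_\epsilon\geq\frac{1}{2v_\epsilon}\big(\|\nabla^2u\|^2+v^2(R-2K)\big)\geq-\frac{v^2}{v_\epsilon}K.$$
Let $I$ be a compact set of regular values. Integrating, applying the coarea formula and the Gauss-Bonnet Theorem, and letting $\epsilon\to0$, we obtain
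\begin{equation}\label{int}
\int_{\partial W}\partial_\nu v\,d\sigma\geq\int_I\Big(\int_{\partial S_t}\kappa-2\pi\chi(S_t)\Big)dt-C\int_{t\notin I}Area(S_t)\,dt,
\end{equation}
where $\partial_\nu v$ is taken to be zero where $v=0$.

Along $\partial W$ write $\nabla u=we+n\nu$, with $w\geq0$ and $e$ a unit tangent vector, and let $\tau$ be a unit vector tangent to $\partial S_t$. The outward conormal of $S_t$ is $(w\nu-ne)/v$. On $\Sigma$ we have $\Delta_\Sigma u_0=0$. Hence $\operatorname{div}_\Sigma e=-e(w)/w$ and $\nabla^2u(\nu,\nu)=-Hn$, while $\nabla^2u(e,\nu)=e(n)-w\Pi(e,e)$. Therefore
$$\kappa w=\frac{w^2\Pi(\tau,\tau)+n\,e(w)}{v},\qquad\partial_\nu v=\frac{w\,e(n)-w^2\Pi(e,e)-Hn^2}{v},$$
and so
\begin{equation}\label{bdry}
\kappa w-\partial_\nu v=Hv-\Big\langle\nabla u_0,\nabla\operatorname{arcsinh}\frac nw\Big\rangle\qquad\text{on }\Sigma.
\end{equation}
On $\partial_0W$ we have $n=0$, and $\kappa w-\partial_\nu v=Hv$ is the free boundary identity of Lemma \ref{min}.

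The function $\kappa w$ is bounded. So we may let $I$ exhaust the regular values in (\ref{int}), which gives
$$\int_{\partial W}(\kappa w-\partial_\nu v)d\sigma\leq2\pi\int_0^1\chi(S_t)dt.$$
The last term of (\ref{bdry}) integrates to zero, because $u_0$ is harmonic and $\operatorname{arcsinh}(n/w)$ grows at most logarithmically at the finitely many zeros of $du_0$. Since $H>0$ and $v\geq w$, we obtain (\ref{chi}).
\end{proof}

\section{Proof of Theorem \ref{nec}}\label{four}

\subsection{A system of free boundary discs}

\begin{proposition}\label{discs}
Let $(M,\Sigma)$ be admissible, with $\Sigma$ of genus $m$. After modifying $M$ away from $\Sigma$, we may assume that the pair is reduced. In a reduced pair, $b_1(M)=m$ and $\partial_0M$ consists of spheres. Moreover, there are disjoint free boundary minimal discs $D_1,\dots,D_m$ whose boundaries cut $\Sigma$ into a connected planar surface.
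\end{proposition}

\begin{proof}
If the pair is not reduced, some class in $H_2(M,\partial_0M;\mathbb Z)$ is nonzero in $H_2(M,\partial M;\mathbb R)$. By Lemma \ref{min}, there is a nonseparating minimal sphere or free boundary disc disjoint from $\Sigma$. Cutting along it and applying Lemma \ref{cap} lowers $b_1(M)$ by one. After finitely many steps the pair is reduced.

Let $\mathcal L\subset H_1(\Sigma;\mathbb Q)$ be the image of $H_2(M,\partial M;\mathbb Q)$ under the boundary map followed by projection. It is the projection of a Lagrangian subspace of $H_1(\partial M;\mathbb Q)$, so $\dim\mathcal L\geq m$. The discs of Lemma \ref{min} have boundary length at most $2\pi/\min H$. Hence their boundaries represent only finitely many classes in $H_1(\Sigma)$.

Choose an integral class in $H_2(M,\partial M)$ whose image lies in none of the proper subspaces of $\mathcal L$ spanned by subsets of this finite set. The discs which represent it have disjoint boundaries spanning $\mathcal L$. Thus $\mathcal L$ is isotropic, $\dim\mathcal L=m$, and we can choose $m$ discs with independent boundaries. As the pair is reduced, $b_1(M)=\dim\mathcal L=m$. Finally, $b_1(M)$ is at least the total genus of $\partial M$, so $\partial_0M$ consists of spheres.
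\end{proof}

Let $B$ be the result of cutting $M$ along the discs, so that $b_1(B)=0$. The discs define an epimorphism from $\pi_1(M)$ to the free group of rank $m$. The associated cover $\widehat M$ is a tree of copies of $B$. By (K1), the preimage of $\Sigma$ is $\Omega=\Omega(\Gamma)$, where the deck group $\Gamma$ is a Schottky group. If $M$ is a handlebody, then it is already reduced and the epimorphism is an isomorphism.

\begin{lemma}\label{sub}
Let $G\subset\Gamma$ be a subgroup of finite rank $r\geq1$, and let $Z\subset\Omega/G$ be compact. There is a reduced pair $(W,\Sigma_W)$ such that $\Sigma_W$ has genus $r$ and contains $Z$, with the same metric and mean curvature. Moreover, $b_1(W)=r$, and there is a homomorphism $\pi_1(W)\to G$ which is onto on $\pi_1(\Sigma_W)$ and describes the cover $\Omega\to\Omega/G$ over $Z$.
\end{lemma}

\begin{proof}
The manifold $\widehat M/G$ consists of copies of $B$ glued along discs according to a graph with fundamental group $G$. Take a finite connected subgraph carrying $G$, so large that the corresponding union of copies contains $Z$ away from its free faces. Apply Lemma \ref{cap} to this union. The surface $\Sigma_W$ consists of planar pieces glued according to the subgraph and capped by discs, so its genus is $r$. Since $b_1(B)=0$, the group $H^1(W;\mathbb R)$ is the cohomology of the subgraph, which injects into $H^1(\Sigma_W;\mathbb R)$.
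\end{proof}

\subsection{Convergence of the Poincar\'e series}

\begin{proof}[Proof of Theorem \ref{nec}, except item II)]
By Lemma \ref{sign} and Proposition \ref{discs}, we may assume that $(M,\Sigma)$ is reduced. Apply Lemma \ref{sub} to $G=\langle\gamma\rangle$ and a compact exhaustion $Z_j$ of $\Omega/G$. We obtain reduced pairs $(W_j,\Sigma_j)$ in which $\Sigma_j$ is a torus.

Let $u_j:\Sigma_j\to\mathbb R/\mathbb Z$ be a harmonic map inducing the epimorphism $\pi_1(\Sigma_j)\to G\cong\mathbb Z$. It is linear in flat conformal coordinates, so each fiber is a single circle. By Proposition \ref{level}, the surfaces $S_t$ are connected with nonempty boundary. Thus $\chi(S_t)\leq1$ and
\begin{equation}\label{torus}
\int_{Z_j}H\|\nabla u_j\|d\sigma\leq2\pi.
\end{equation}

The cyclic cover of $\Sigma_j$ is $\mathbb C^*$. Hence, on the preimage of $Z_j$ in $\Omega$, there is an injective holomorphic function $\phi_j$ with values in $\mathbb C^*$ such that
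$$\phi_j\circ\gamma=\lambda_j\phi_j,\qquad|\lambda_j|>1,\qquad du_j=\frac{d\log|\phi_j|}{\log|\lambda_j|}.$$
Normalize $\phi_j=1$ at a fixed point. By the Koebe distortion theorem, a subsequence converges locally uniformly to a function $\phi:\Omega\to\mathbb C^*$. A lift of a curve $\partial D_i$ which separates the fixed points of $\gamma$ is nonseparating in $\Sigma_j$, so its image under $\phi_j$ winds around $0$. Therefore $\phi$ is not constant. It is then injective, and M\"obius by (K1). It follows that $\phi(z)=cz$ and $\lambda_j\to\lambda$. Now (\ref{torus}) and Fatou's Lemma give (\ref{main}).

Let $V\subset\Omega\cap\mathbb C$ be a small disc which projects injectively to $\Sigma$. Since $H$ is bounded below, (\ref{main}) shows that
$$\sum_{\beta\in G\backslash\Gamma}\int_V\Big|\frac{\beta'}{\beta}\Big|dx\,dy<\infty.$$
Furthermore,
$$\sum_{l\in\mathbb Z}\frac{|(\gamma^l\beta)'|}{1+|\gamma^l\beta|^2}=\Big|\frac{\beta'}{\beta}\Big|\sum_{l\in\mathbb Z}\frac{|\lambda^l\beta|}{1+|\lambda^l\beta|^2}\leq C(\lambda)\Big|\frac{\beta'}{\beta}\Big|.$$
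So the Poincar\'e series, measured in the spherical metric, converges at exponent $1$ at almost every point of $V$. By (K2), $\delta(\Gamma)<1$.
\end{proof}

\subsection{Sharpness}

\begin{proof}[Proof of item II)]
For large $s$, let $P_s$ be the disc $|z|\leq s$ minus the open discs of radius $1/s$ about $\pm1$. Solve $\Delta\psi=-1$ on $P_s$ with zero boundary values, and put
$$M=\{(z,t)\in P_s\times\mathbb R:\Phi\leq0\},\qquad\Phi=\epsilon^{-2}t^2-\psi(z).$$
This is a smooth handlebody of genus two. For small $\epsilon$, its boundary satisfies
$$H\|\nabla\Phi\|=1+\frac{2\epsilon^{-2}\|\nabla\psi\|^2+\nabla^2\psi(\nabla\psi,\nabla\psi)}{\|\nabla\Phi\|^2}>0.$$

The symmetry $t\mapsto-t$ lifts to an anticonformal involution of $\Omega$ which commutes with $\Gamma$ and has fixed points. By (K1) it is the reflection in a circle. Thus $\Gamma$ is Fuchsian, and $\mathbb H^2/\Gamma$ is the pair of pants $\partial M\cap\{t>0\}$. If $s\to\infty$ and $\epsilon\to0$ fast enough, each of its three ends contains an annulus whose modulus tends to infinity. So the three boundary geodesics become short, and $\Gamma$ converges, up to conjugation, to the group of the thrice-punctured sphere. The limit set of that group is a circle, and (K3) gives $\delta(\Gamma)\to1$.
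\end{proof}

\section{Proof of Theorem \ref{nonex}}\label{five}

Our surfaces are spheres with many copies of one torus attached. We first use Theorem \ref{nec} to show that the attaching curves lift to closed curves in the Schottky cover given by any fill-in. We then find a harmonic map for which the right side of (\ref{chi}) is negative.

Fix a torus $E$ which is close to the square torus and has no anticonformal automorphism. Write $E=\Omega(\langle\gamma_0\rangle)/\langle\gamma_0\rangle$, where $\gamma_0$ is a loxodromic map of the $w$-sphere which pairs two disjoint round discs in $|w|<1$. Let $E^\circ$ be $E$ minus the point $w=\infty$, and let $E(r)=E^\circ\setminus\{|w|>r\}$ for $r\geq1$.

\subsection{Tori attached by long necks}

\begin{proposition}\label{neck}
There is $r_0$ with the following property. Let $X=\Omega/\Gamma$, where $\Gamma$ is a Schottky group of rank $m$ with $\delta(\Gamma)\leq1$. Suppose that $X$ contains $m$ disjoint holomorphic copies of $E(r)$, with $r\geq r_0$. Then the fundamental group of each copy has cyclic image in $\Gamma$.
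\end{proposition}

\begin{proof}
We call the copies \emph{tags}. A two-generator subgroup of a free group is cyclic or free of rank two. So a tag with noncyclic image is $\pi_1$-injective into $\Gamma$. Suppose that there are counterexamples $X_i=\Omega_i/\Gamma_i$ with $r_i\to\infty$, and choose each one of least genus $m_i$ for the given $r_i$. We pass to subsequences freely.

\smallskip
\emph{Step 1: a volume bound.} The planar complement $P_i$ of the tags is $\pi_1$-injective into $\Gamma_i$. Otherwise, by the Loop Theorem, an essential simple curve of $P_i$ bounds a disc in the handlebody of $\Gamma_i$. This disc splits off a handlebody of smaller genus whose boundary contains an injective tag. Its group is a Schottky subgroup of $\Gamma_i$, and the corresponding tags embed in its conformal boundary. This contradicts minimality.

Consequently, all tags are injective. A closed geodesic of $X_i$ which lifts to a closed curve in $\Omega_i$ cannot be homotoped into a tag or into $P_i$. So it crosses a geodesic homotopic to the boundary of a tag, and these geodesics have length $O(1/\log r_i)$. By the Collar Lemma, $\Omega_i$ has injectivity radius at least $1$ for large $i$. Thus (\ref{core}) holds in $N_i=\mathbb H^3/\Gamma_i$.

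\smallskip
\emph{Step 2: charts.} Write $E^\circ=\mathbb D/F$ with $F$ Fuchsian, and let $U_i\subset\mathbb D$ be the preimage of $E(r_i)$. A \emph{chart} of a tag $T$ is a lift $U_i\to\Omega_i$ of the map $U_i\to T$. It is injective, and its image is a component of the preimage of $T$. Write it as $\beta\circ\phi$, where $\beta$ is M\"obius and $\phi(z)=z+O(z^3)$. Fix $o\in\mathbb H^3$, and let $x_T\in N_i$ be the projection of $\beta(o)$.

Choose any tags $T_i$, and conjugate $\Gamma_i$ so that $\phi_i$ itself is a chart. Then $\phi_i\circ f=\theta_i(f)\circ\phi_i$ for $f\in F$, where $\theta_i$ is an isomorphism onto the stabilizer of $\phi_i(U_i)$. By compactness of normalized univalent maps, $\phi_i$ converges to a univalent map $\phi$ on $\mathbb D$, and $\theta_i$ converges to a faithful representation $\theta$. Since $E^\circ$ has finite type, $\phi(\mathbb D)$ is an invariant component of the domain of discontinuity of $\theta(F)$. So the limit set is the continuum $\partial\phi(\mathbb D)$. By (K3) it has dimension at most $1$, and hence is a circle. The normalization now gives
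$$\phi_i\to\mathrm{id},\qquad\theta_i(f)\to f\quad(f\in F).$$

\smallskip
\emph{Step 3: the tags are isolated.} Let $\beta_i\circ\phi_i'$ be charts of tags $T_i'$, and suppose that $\beta_i\to\beta$. We claim that $\beta\in F$, and that $T_i'=T_i$ and $\beta_i=\theta_i(\beta)$ for large $i$. Note that this covers convergent sequences $\beta_i\in\Gamma_i$, with $\phi_i'=\phi_i$.

By (K3), the limit set of $\langle F,\beta F\beta^{-1}\rangle$ has dimension at most $1$. As it contains the unit circle, it equals the unit circle. So $\beta$ preserves this circle.

If $\beta(\mathbb D)=\mathbb D$, the images of the two charts overlap for large $i$. Then $T_i'=T_i$ and $\beta_i=\theta_i(f_i)$ with $f_i\in F$. Since $f_i(0)\to\beta(0)$, we have $f_i=\beta$ for large $i$, as claimed.

Suppose instead that $\beta(\mathbb D)$ is the exterior disc $\mathbb D^*$. The elements of $\beta F\beta^{-1}$ preserve $\mathbb D$ and are limits of elements of $\Gamma_i$. By the first case, $\beta F\beta^{-1}\subset F$, and equality holds by symmetry. Then $z\mapsto1/\overline{\beta(z)}$ induces an anticonformal automorphism of $E^\circ$, and hence of $E$. This contradiction proves the claim.

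\smallskip
\emph{Step 4: an empty disc.} By Step 3, there are $t_i\to\infty$ such that the $m_i$ balls $B(x_T,t_i)$ are disjoint. By (\ref{core}), we can choose $T_i$ so that
$$vol\big(C_1\cap B(x_{T_i},t_i)\big)\leq V_0.$$
With this choice, the limit sets $\Lambda_i$ do not accumulate in $\mathbb D^*$. Indeed, suppose that they accumulate at $\xi\in\mathbb D^*$. They also accumulate at the fixed points of $F$. So geodesics in the convex hulls of $\Lambda_i$ converge to a geodesic ending at $\xi$. Close to $\xi$, its $2$-neighborhood embeds in $\mathbb H^3/F$. By Step 3, arbitrarily long pieces of its $\frac12$-neighborhood embed in $C_1\cap B(x_{T_i},t_i)$ for large $i$. This violates the volume bound.

\smallskip
\emph{Step 5: a torus outside the tags.} Let $\beta_i\circ\phi_i'$ be charts with $\beta_i$ divergent. Then there are points $a,b$ such that $\beta_i\to a$ locally uniformly off $b$, and $\beta_i^{-1}\to b$ locally uniformly off $a$. Both $\Lambda_i$ and $\beta_i^{-1}\Lambda_i$ accumulate at all fixed points of $F$. Hence $a$ is a limit of points of $\Lambda_i$, and $b$ is a limit of points of $\beta_i^{-1}\Lambda_i$. In particular, $a\notin\mathbb D^*$ and $b\notin\mathbb D$. If $\beta_i\in\Gamma_i$, then also $b\notin\mathbb D^*$.

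Let $L\subset\mathbb D^*$ be compact. Combining the last paragraph with Step 3, we obtain two facts for large $i$.
\begin{itemize}
\item[i)] The projection of $L$ to $X_i$ misses the part $E(1)$ of every tag.
\item[ii)] Every element of $\Gamma_i$ which does not move $L$ off itself is $\theta_i(f)$, with $f$ in a fixed finite subset of $F$.
\end{itemize}
Take two simple closed curves in the punctured torus $\mathbb D^*/F$ which cross transversally at exactly one point. Lift them to arcs in $\mathbb D^*$ which cross at an interior point, and perturb their ends so that they close up in $X_i$. By ii), the resulting curves cross exactly once. By i), they lie in the complement of the $m_i$ copies of $E(1)$, which is planar. This is impossible.
\end{proof}

\subsection{Construction of the surfaces}
For $\mu\in\mathbb C$, let $v_\mu$ be the harmonic function on $E^\circ$, unique up to a constant, such that $v_\mu-\operatorname{Re}(\mu w)$ is bounded near the puncture.

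\begin{lemma}\label{model}
There are a basis $b_1,b_2$ of $H_1(E;\mathbb Z)$, open arcs $I_1,I_2$ of the unit circle, and constants $r_1\geq2$ and $\epsilon_1,d>0$ with the following property. Let $\mu/|\mu|\in I_j$, and let $v$ be harmonic on $E(2r_1)$ with $\|dv-dv_\mu\|_{L^2}\leq\epsilon_1|\mu|$. Then:
\begin{itemize}
\item[i)] For every value in some interval of length $d|\mu|$, the function $v$ has a closed level curve in $E(r_1)$ of class $\pm b_j$.
\item[ii)] The restriction of $v$ to $|w|=r_1$ has exactly two critical points, and $v$ extends from a neighborhood of this circle to the disc $|w|\leq r_1$ without critical points.
\item[iii)] All regular closed level curves of $v$ in $E(r_1)$, oriented by the gradient, represent the same class $\pm b_j$.
\end{itemize}
\end{lemma}

\begin{proof}
On the square torus, with coordinate $\zeta=x+iy$, the harmonic function with pole $\operatorname{Re}(1/\zeta)$ may be taken odd in $x$. By the maximum principle it is positive for $0<x<\frac12$. By Hopf's Lemma, the circle $x=\frac12$ is a regular level curve. A rotation gives a function for which $y=\frac12$ is a regular level curve. These properties persist under small changes of the torus, of the direction of the pole, and of the function. This proves i).

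For large $r_1$ and then small $\epsilon_1$, the function $v$ is as close as we wish to an affine function near $|w|=r_1$, after rescaling. This proves ii).

By the maximum principle, a closed level curve cannot bound a compact part of $E(r_1)$. Hence any two such curves are nonseparating and bound an annulus. On this annulus $v$ lies between its two boundary values, so the two orientations agree. This proves iii).
\end{proof}

Put $q_1=-1$ and $q_2=1$. For $c_1,c_2\in\mathbb C^*$, consider the conditions
\begin{equation}\label{dir}
\text{the direction of }\ \frac{c_j}{(z-q_j)^2}\ \text{ belongs to }I_j,\qquad j=1,2.
\end{equation}
Each condition places $z$ in an open double cone with vertex $q_j$, and two such cones always meet. By compactness of the set of directions, there are finitely many closed discs in $\mathbb C\setminus\{q_1,q_2\}$ such that, for all $c_1$ and $c_2$, one of them satisfies (\ref{dir}) at every point. Let $\mathcal K$ be their union, and fix a point $q_0\notin\mathcal K\cup\{q_1,q_2\}$.

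We will choose a small $\rho_0>0$, then a large $A$, then a large integer $k$. Let
$$\mathcal H=\{q_0,q_1,q_2\}\cup\big(\mathcal K\cap k^{-1}\mathbb Z[i]\big).$$
Put $\rho_h=\rho_0$ for $h\in\{q_0,q_1,q_2\}$, and $\rho_h=Ak^{-2}$ for the grid points. We may assume that the discs with centers $h$ and radii $4(r_0+r_1)\rho_h$ are disjoint.

For $h\neq q_0$, let $\gamma_h$ be the conjugate of $\gamma_0$ by $w\mapsto h+\rho_hw$. These maps generate a classical Schottky group $\Gamma_\varepsilon$. Its quotient surface arises from the sphere by replacing each disc $|z-h|<\rho_h$, $h\neq q_0$, with a copy $T_h$ of $E(1)$.

Let $t=\frac12+\frac\varepsilon2$, where we may assume $\varepsilon<1$. We have $\sum_{l\neq0}|(\gamma_0^l)'(w)|^t\leq C_t|w|^{-2t}$ for $|w|\geq2$. For $|z-h|\leq\rho_h$,
$$\sum_{h'\neq h}\Big(\frac{\rho_{h'}}{|z-h'|}\Big)^{2t}\leq C_t'\big(\rho_0^{2t}+A^{2t}k^{2-4t}\big).$$
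The right side is small when $\rho_0$ is small and $k$ is large. By the chain rule, the Poincar\'e series at exponent $t$ is then dominated by a geometric series. Hence $\delta(\Gamma_\varepsilon)<\frac12+\varepsilon$.

Now vary the conformal structure inside the disc $|z-q_0|<\rho_0$. No nonzero holomorphic quadratic differential vanishes on this disc. So the map from Beltrami coefficients compactly supported in it to Teichm\"uller space is a submersion at $0$. Thus the surfaces obtained in this way contain an open neighborhood $\mathcal U$ of $\Omega(\Gamma_\varepsilon)/\Gamma_\varepsilon$.

\subsection{Harmonic forms}
Fix $q\in\{q_1,q_2\}$ and a set $J$ of grid points. Let $X'$ be a closed Riemann surface obtained from the sphere with holes $|z-h|<\rho_h$ by filling the holes $h\in J\cup\{q\}$ with $T_h$, and the other holes with discs carrying arbitrary conformal structures.

Let $\eta\in H^1(E;\mathbb Z)$ be primitive. Its harmonic representative on $E$ has the form
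$$\omega_E=\operatorname{Re}\big(c\,w^{-2}(1+O(w^{-1}))\,dw\big),$$
where $c=c(\eta)$. Here $|c|$ is bounded below and the error term is uniform, because $\omega_E$ is the real part of a multiple of one nowhere vanishing holomorphic form. Let $\omega$ be the harmonic form on $X'$ whose periods are given by $\eta$ on $T_q$ and vanish on $T_p$ for $p\in J$.

\begin{lemma}\label{field}
For $p\in J$, put $\mu_p=c\rho_0\rho_p(p-q)^{-2}$. If $\rho_0$ is small, and $k$ is large in terms of $\rho_0$ and $A$, then
$$\|\omega-dv_{\mu_p}\|_{L^2}\leq\epsilon_1|\mu_p|$$
on the copy of $E(2r_1)$ around $T_p$. The requirements on $\rho_0$ and $k$ do not depend on $q$, $J$, $\eta$ or the discs.
\end{lemma}

\begin{proof}
Outside the holes write $\omega=\operatorname{Re}(f\,dz)$. The periods of $\omega$ and $*\omega$ around each hole vanish. So $f=\sum_hf_h$, where $f_h$ is holomorphic outside the hole $h$ and is $O(z^{-2})$ at infinity. Put
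$$s=\max_h\ \sup_{|z-h|\leq2\rho_h}|f-f_h|.$$

Fix $h$ and use the coordinate $w=(z-h)/\rho_h$. Let $v^+$ be the primitive of $\operatorname{Re}((f-f_h)dz)$ which vanishes at $w=0$. Let $\xi$ be a cutoff function equal to $0$ near $|w|=1$ and to $1$ for $|w|\geq2$. The filling of this one hole, together with $\{|w|\geq1\}\cup\{\infty\}$, is a closed surface. On it, $\omega-d(\xi v^+)$ extends to a closed form, equal to $\operatorname{Re}(f_hdz)$ for $|w|\geq2$.

This form is $\omega_E+d\varphi$ if $h=q$, and $d\varphi$ otherwise. The Laplacian of $\varphi$ is $-\Delta(\xi v^+)$, which is supported in $1\leq|w|\leq2$. Integration by parts and the Poincar\'e inequality on this annulus give
\begin{equation}\label{energy}
\|d\varphi\|_{L^2}\leq C\rho_h\sup_{|w|\leq2}|f-f_h|,
\end{equation}
with $C$ independent of the filling. Therefore, for $|z-h|\geq3\rho_h$,
$$|f_h(z)|\leq\frac{Cs\rho_h^2}{|z-h|^2}\quad(h\neq q),\qquad\Big|f_q(z)-\frac{c\rho_0}{(z-q)^2}\Big|\leq\frac{C|c|\rho_0^2}{|z-q|^3}+\frac{Cs\rho_0^2}{|z-q|^2}.$$

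For $|z-h|\leq2r_1\rho_h$ we have
$$\sum_{h'\neq h}\frac{\rho_{h'}^2}{|z-h'|^2}\leq C\vartheta,\qquad\vartheta=\rho_0^2+A^2k^{-2}\log k.$$
Summing the preceding bounds gives $s\leq C|c|\rho_0+C\vartheta s$. Hence $s\leq C|c|\rho_0$ when $\vartheta$ is small. Summing once more, we find
$$\sup_{|z-p|\leq2r_1\rho_p}\big|\rho_p(f-f_p)-\mu_p\big|\leq C(\rho_0+\vartheta+\rho_p)|\mu_p|.$$
Finally, apply the argument for (\ref{energy}) to $\omega-dv_{\mu_p}$ at the hole $p$. It bounds the required norm by a constant times the left side of the last inequality.
\end{proof}

\subsection{Counting level curves}

\begin{proof}[Proof of Theorem \ref{nonex}]
Suppose that $Q_g^{1,0}(M,\partial M)\geq0$ and that a component $\Sigma$ of $\partial M$ belongs to $\mathcal U$. Since $\mathcal U$ is open, Lemma \ref{sign} and Proposition \ref{discs} allow us to assume that $(M,\Sigma)$ is reduced. Let $\Gamma$ be the Schottky group of Section \ref{four}, which need not be $\Gamma_\varepsilon$.

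By Theorem \ref{nec}, $\delta(\Gamma)<1$. By Proposition \ref{neck}, each $\pi_1(T_h)$ has cyclic image $G_h$ in $\Gamma$, so each $\partial T_h$ lifts to a closed curve. The groups $G_h$ generate $\Gamma$, and their number is the rank of $\Gamma$. Hence each is infinite cyclic, and we obtain a primitive class $\eta_h:H_1(T_h)\to G_h\cong\mathbb Z$.

Put $c_j=c(\eta_{q_j})$, and choose one of the discs of $\mathcal K$ on which (\ref{dir}) holds. It contains at least $2c_0k^2$ grid points, where $c_0>0$ depends only on $\mathcal K$. For each such point $p$, at least one of $\eta_p(b_1)$ and $\eta_p(b_2)$ is nonzero. So there are $j\in\{1,2\}$ and a set $J$ of at least $c_0k^2$ of these points with
\begin{equation}\label{good}
\eta_p(b_j)\neq0\qquad\text{for all }p\in J.
\end{equation}
Put $q=q_j$.

Remove from $\Sigma$ the interiors of all $T_h$ with $h\notin J\cup\{q\}$, and call the result $Y$. The image $G$ of $\pi_1(Y)$ in $\Gamma$ is generated by the groups $G_h$, $h\in J\cup\{q\}$, and $Y$ lifts to $\Omega/G$. Apply Lemma \ref{sub} with $Z=Y$. The genus of $\Sigma_W$ is the rank of $G$, which is at most the genus of $Y$. Hence they are equal, and $\Sigma_W$ is $Y$ capped by discs. Thus $\Sigma_W$ is a surface $X'$ as in Lemma \ref{field}. Comparing ranks, we also see that $H_1(G)=\bigoplus G_h$, the sum being over $J\cup\{q\}$.

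Consequently, the class equal to $\eta_h$ on one $T_h$ and to zero on the others extends to an integral class on $W$. Let $u_0:\Sigma_W\to\mathbb R/\mathbb Z$ be a harmonic map in this class for $h=q$. By Lemma \ref{field} and (\ref{dir}), Lemma \ref{model} applies to a real lift of $u_0$ around each $T_p$, $p\in J$. Write $T_p^+$ for the copy of $E(r_1)$ containing $T_p$.

Replace each $T_p^+$ by a disc, and extend $u_0$ as in Lemma \ref{model} ii). We obtain a map from a torus to the circle in a primitive class. Its critical points are zeros of a harmonic form, so they have negative index. By the Poincar\'e-Hopf Theorem there are none, and each fiber is a single circle. By ii), the arcs of a regular level set join the same pairs of points of $\partial T_p^+$ in $T_p^+$ as they do in the disc.

It follows that, for almost every $t$, the set $u_0^{-1}(t)$ consists of one main curve and a number $n(t)$ of closed curves contained in the sets $T_p^+$. By Lemma \ref{model} i),
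\begin{equation}\label{count}
\int_0^1n(t)\,dt\geq d\sum_{p\in J}|\mu_p|\geq c_3\rho_0A,
\end{equation}
where $c_3>0$ depends only on $E$ and $\mathcal K$.

Now consider the surfaces $S_t\subset W$ of Proposition \ref{level}. Suppose that a component $S$ of $S_t$ does not contain the main curve. As $S$ meets $\Sigma_W$, it contains a closed curve in some $T_p^+$. By Lemma \ref{model} iii) and (\ref{good}), the extension of $\eta_p$ to $W$ is nonzero on $\partial S\cap\Sigma_W$. It vanishes on the rest of $\partial S$, because $\partial_0W$ consists of spheres. This is impossible, since $\partial S$ bounds in $W$.

Hence $S_t$ is connected and has at least $1+n(t)$ boundary curves, so $\chi(S_t)\leq1-n(t)$. From (\ref{chi}) and (\ref{count}) we obtain
$$0<\int_{\Sigma_W}H\|\nabla u_0\|d\sigma\leq2\pi(1-c_3\rho_0A).$$
Choosing $A>1/(c_3\rho_0)$, and then $k$ large, gives a contradiction and completes the proof.
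\end{proof}

\end{document}
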